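# Bi-Lipschitz charts and diffeomorphism finiteness under $L^{n/2}$ curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that closed Riemannian $n$-manifolds that are uniformly Ahlfors regular and have bounded $\int|\mathrm{Rm}|^{n/2}$ fall into finitely many diffeomorphism types. This removes the Ricci curvature hypothesis from the theorems of Anderson–Cheeger and Jiang–Wei, and answers a question of Lee and Lee. The main step is that a noncollapsed ball with small $L^{n/2}$ curvature contains an almost isometric chart of definite size. We deduce Toro's parametrization theorem in all dimensions. We also show that its hypothesis cannot be weakened to a BMO condition, which answers a question of Semmes in the negative.

## 1. Introduction

### Previous results

**Finiteness.** Anderson and Cheeger [AC] proved that closed $n$-manifolds with
$$|\mathrm{Ric}|\le\lambda,\qquad \mathrm{Vol}\ge v,\qquad \mathrm{diam}\le D,\qquad \int|\mathrm{Rm}|^{n/2}\le\Lambda$$
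have finitely many diffeomorphism types. Jiang and Wei [JW] removed the upper Ricci bound. Lee and Lee [LL] replaced all Ricci bounds by Ahlfors regularity and a Sobolev inequality. They proved that Gromov–Hausdorff limits are then topological manifolds away from finitely many points, and asked whether the finiteness theorem holds without a Ricci assumption.

**Charts.** On surfaces, small integral curvature gives bi-Lipschitz charts [To, MŠ, Fu, BL]. For $n\ge3$ and small $L^{n/2}$ curvature, Ricci flow gives bi-Hölder charts and, globally, a diffeomorphism with $\mathbb R^n$ [CCL, CHL, CM, LL]. The version without pointwise curvature bounds, [LL], assumes a Sobolev inequality and a volume growth bound. Bi-Lipschitz charts were known under stronger integrability: $L^p$ with $p>n/2$ [Ya], or the Lorentz space $L^{n/2,1}$ for metrics on $\mathbb R^n$ [MR]. At the exponent $n/2$ elliptic estimates do not bound the metric, because $W^{2,n/2}\not\subset L^\infty$.

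**Submanifolds.** Toro [To] proved that graphs of $W^{2,2}(\mathbb R^2)$ functions have local bi-Lipschitz parametrizations. Martino and Rivière [MR] treated even $n$ when the second fundamental form $\mathrm{II}$ is small in $W^{n/2-1,2}$. Semmes [Se] gave bi-Hölder parametrizations of chord-arc surfaces with small constant, and asked whether bi-Lipschitz ones exist. They do under additional square-summability conditions [DT]. To my knowledge, both the $W^{2,n}$ case of Toro's theorem and Semmes's question were open.

### New results

**Theorem A.** Let $n\ge3$ and $K,\Lambda>0$. There are only finitely many diffeomorphism types of closed connected Riemannian $n$-manifolds with
$$K^{-1}s^n\le \mathrm{Vol}\,B(x,s)\le Ks^n\quad(x\in M,\ 0<s\le\mathrm{diam}\,M),\qquad \int_M|\mathrm{Rm}|^{n/2}\le\Lambda .$$

By the Bishop–Gromov inequality this contains the finiteness theorems of [AC] and [JW]. It answers the question of [LL], and needs no Sobolev inequality.

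A smooth map $F$ between Riemannian $n$-manifolds has *distortion $\le\eta$* if $e^{-\eta}|v|\le|dF(v)|\le e^\eta|v|$ for all tangent vectors $v$. Let $B_r\subset\mathbb R^n$ be the open ball of radius $r$ about $0$. An *$\eta$-chart of radius $r$ at $x$* is a smooth embedding $\phi:B_r\to M$ of distortion $\le\eta$ with $\phi(0)=x$.

**Theorem B.** Let $n\ge3$ and $\kappa>0$. There are $\varepsilon_0(n,\kappa)>0$, $c_0(n,\kappa)>0$ and $C_0(n)$ such that the following holds for every smooth Riemannian $n$-manifold $M$ and every $0<\varepsilon\le\varepsilon_0$.

1. Suppose that $\bar B(p,R)$ is compact, that $\mathrm{Vol}\,B(x,s)\ge\kappa s^n$ whenever $d(p,x)+s\le R$, and that $\|\mathrm{Rm}\|_{L^{n/2}(B(p,R))}\le\varepsilon$. Then $p$ has a $C_0\varepsilon$-chart of radius $c_0R$.
2. Suppose that $M$ is complete and connected, that $\mathrm{Vol}\,B(x,s)\ge\kappa s^n$ for all $x,s$, and that $\|\mathrm{Rm}\|_{L^{n/2}(M)}\le\varepsilon$. Then there is a diffeomorphism $\mathbb R^n\to M$ of distortion $\le C_0\varepsilon$.

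**Theorem C.** Let $3\le n<N$.

1. Let $\iota:M^n\to\mathbb R^N$ be a complete connected immersed submanifold with $\|\mathrm{II}\|_{L^n}\le\varepsilon$, where $0<\varepsilon\le\varepsilon(n,N)$. There is a diffeomorphism $\Phi:\mathbb R^n\to M$ such that $\iota\circ\Phi$ is a $(1+C(n,N)\varepsilon)$-bi-Lipschitz embedding into $\mathbb R^N$.
2. Let $u\in W^{2,n}_{\rm loc}$ be a real function on an open subset of $\mathbb R^n$, and let $L>1$. Every point of the graph of $u$ has a neighbourhood in the graph that is $L$-bi-Lipschitz to a Euclidean ball.

Call a hypersurface $S\subset\mathbb R^{n+1}$ with unit normal $\nu$ an *$\varepsilon$-chord-arc surface* if for every ball $B=B(X,r)$ with $X\in S$ there is a unit vector $\nu_B$ such that
$$\int_{S\cap B}|\nu-\nu_B|\le\varepsilon r^n,\qquad \sup_{Y\in S\cap B}|(Y-X)\cdot\nu_B|\le\varepsilon r,\qquad \big|\mathcal H^n(S\cap B)-|B_r|\big|\le\varepsilon r^n .$$

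**Theorem D.** Let $n\ge2$ and $\varepsilon>0$. For every $L$ there is $u\in C_c^\infty(\mathbb R^n)$ with $\|\nabla u\|_{\rm BMO}\le\varepsilon$ whose graph is an $\varepsilon$-chord-arc surface with no $L$-bi-Lipschitz embedding into $\mathbb R^n$. If $u$ is allowed to be nonsmooth at one point, there is such a graph with no bi-Lipschitz embedding into $\mathbb R^n$ at all.

### Method

We carry the scheme of Debin's compactness theorem for surfaces [De] to higher dimensions. Where curvature does not concentrate, Debin writes the logarithm of the conformal factor as a potential of the curvature plus a harmonic term, and bounds the harmonic term. He then shows that the charts have uniform size, and patches them.

We apply the same splitting to the differential of a Coulomb coframe. Such coframes were used to build coordinates by Hélein and in [MR]. The potential then lies only in $W^{1,n}$ and has no sup bound. The new point is that it is needed only modulo exact forms, so the Bourgain–Brezis inequality replaces it by a bounded form. Uniform size comes from a blow-up argument in the style of Anderson [An]. Theorem D is proved separately, using Bishop's carpet [Bi].

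Constants $C,c$ depend only on $n$ unless stated otherwise.

## 2. Patching charts

In this section metrics need only be continuous. If $\phi$ is an $\eta$-chart of radius $r$ at $x$, comparing lengths of curves shows that $\phi(B_s)\supset B(x,e^{-\eta}s)$ for $s\le r$, and that $\phi$ is $e^\eta$-bi-Lipschitz on $B_{r/2}$. The first two lemmas go back to F. John.

**Lemma 1.** Suppose that $\bar B(x,s)$ is compact for $s<r$, and that $f:B(x,r)\to\mathbb R^n$ has distortion $\le\eta$, with $f(x)=0$. Then there is an $\eta$-chart $\phi$ of radius $e^{-\eta}r$ at $x$ with $f\circ\phi=\mathrm{id}$. In particular $|f(y)-f(z)|\ge e^{-\eta}d(y,z)$ on $B(x,e^{-2\eta}r)$.

*Proof.* A radial segment of length less than $e^{-\eta}r$ lifts through $f$ starting at $x$, since partial lifts stay in a fixed compact ball. The lifts depend continuously on the segment. Their endpoints define a section $\phi$ of the local diffeomorphism $f$. ∎

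**Lemma 2.** If $u:\bar B_r\to\mathbb R^n$ changes distances by at most $\eta r$, with $\eta$ small, then $|u-T|\le C\eta r$ for some Euclidean isometry $T$.

*Proof.* Assume $r=1$ and $u(0)=0$. By polarization, $|u(x)\cdot u(y)-x\cdot y|\le C\eta$. So the matrix $A$ with columns $u(e_i)$ is $C\eta$-close to an orthogonal matrix, and $|A^{\mathsf T}u(x)-x|\le C\eta$. ∎

A map of small distortion can be uniformly close to an isometry while its derivative rotates. Partitions of unity therefore do not suffice for patching. We mollify at a variable scale instead, in the spirit of Tukia and Väisälä [TV].

**Lemma 3.** Let $0<t_0\le1$. Let $W'\subset W\subset\mathbb R^n$ be open, with $B(x,3t_0)\subset W$ for $x\in W'$. Let $\psi:W\to\mathbb R^n$ have distortion $\le\eta$, with $|\psi-T|\le\eta$ for an isometry $T$. If $\eta\le c(n,t_0)$, there is $\tilde\psi:W'\to\mathbb R^n$ such that:

- $\tilde\psi=T$ where $|x|\le4$, and $\tilde\psi=\psi$ where $|x|\ge6$;
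- $|\tilde\psi-T|\le\eta$, and $\tilde\psi$ has distortion $\le C(n,t_0)\eta$.

*Proof.* Choose a smooth $t:\mathbb R^n\to[0,t_0]$ with $|\nabla t|\le2$, equal to $t_0$ for $|x|\le5$ and to $0$ for $|x|\ge6$. For a radial mollifier $\zeta\in C_c^\infty(B_1)$ put
$$m(x)=\int\psi(x+t(x)z)\,\zeta(z)\,dz .$$
Then $m$ is smooth and $|m-T|\le\eta$. Where $t=0$ we have $m=\psi$ and $Dm=D\psi$.

Suppose $t=t(x)>0$. Lemmas 1 and 2 give an isometry $T_x$ with $|\psi-T_x|\le C\eta t$ on $B(x,t)$. Since $\int z\zeta=0$,
$$Dm(x)-DT_x=\int t^{-1}D_z\big[(\psi-T_x)(x+tz)\big]\,(I+z\otimes\nabla t(x))\,\zeta(z)\,dz .$$
Integration by parts bounds this by $C\eta$. For $|x|\le5$, the same identity with $T$ in place of $T_x$ gives $|Dm-DT|\le C\eta/t_0$.

Take $\tilde\psi=bT+(1-b)m$, where the cut-off $b$ equals $1$ on $B_4$ and $0$ outside $B_5$. ∎

**Proposition 4.** Let $X,Y$ be Riemannian $n$-manifolds and $U\subset X$. Let $h$ be a map, not necessarily continuous, from the $100$-neighbourhood of $U$ to $Y$. Suppose that for each $x\in U$, both $x$ and $h(x)$ have $\eta$-charts of radius $100$, and $h$ changes distances on $B(x,100)$ by at most $\eta$.

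If $\eta\le c$, there is a smooth map $F$ from the $1$-neighbourhood of $U$ to $Y$ with distortion $\le C\eta$ and $d(F,h)\le C\eta$. For $x\in U$, it is injective on $B(x,\frac12)$, and $F(B(x,1))\supset B(h(x),\frac12)$.

*Proof.* Take a maximal $1$-separated set $\{x_i\}\subset U$. The charts bound the number of these points within distance $30$ of any one of them. So we can colour them with colours $1,\dots,N$, where $N=N(n)$, so that points of the same colour are more than $30$ apart.

Put $r_j=3-j/N$, and let $U_j$ be the union of the balls $B(x_i,r_j)$ of colour at most $j$. Starting from $U_0=\emptyset$, we construct $F_j:U_j\to Y$ whose distortion and distance from $h$ are at most $C_j\eta$.

Let $U'$ be the union of the balls $B(x_i,r_j)$ of colour less than $j$. Its $1/N$-neighbourhood lies in $U_{j-1}$. For $x_i$ of colour $j$, take charts $\phi$ at $x_i$ and $\phi'$ at $h(x_i)$. By Lemma 2, $\phi'^{-1}h\phi$ is $C\eta$-close on $\bar B_{10}$ to an isometry $T$. Apply Lemma 3 with
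$$\psi=\phi'^{-1}F_{j-1}\phi,\quad W=B_{10}\cap\phi^{-1}(U_{j-1}),\quad W'=B_8\cap\phi^{-1}(U'),\quad t_0=\tfrac1{10N}.$$
Set $F_j=\phi'\tilde\psi\phi^{-1}$ on $\phi(W')$, and $F_j=\phi'T\phi^{-1}$ on $B(x_i,r_j)\subset\phi(B_4)$. On the rest of $U'$ keep $F_{j-1}$. The definitions agree on overlaps, and the sets $\phi(B_{10})$ of colour $j$ are disjoint. This completes the induction.

Take $F=F_N$. The last assertions follow from Lemma 1, applied to $F$ read in a chart at $h(x)$. ∎

In particular, $F$ is injective on $U$ if $d(hx,hy)\le2C\eta$ forces $d(x,y)<\frac12$.

**Corollary 5.** There is $\eta_1(n)>0$ with the following property. For any $r,V>0$, the closed connected $n$-manifolds with volume at most $V$ and $\eta_1$-charts of radius $r$ at all points have finitely many diffeomorphism types.

*Proof.* Rescale so that $r=100$. Balls of radius $s\le1$ have volume at least $cs^n$, so the class is totally bounded in the Gromov–Hausdorff distance. For two sufficiently close members, Proposition 4 turns a Gromov–Hausdorff approximation into an injective local diffeomorphism. Such a map is a diffeomorphism. ∎

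**Flat limits.** We use the following consequence twice. Suppose that $X_k\to X$ in the pointed Gromov–Hausdorff sense, with approximations $h_k$ from $X$ to $X_k$, and that $\Omega\subset X$ is open. Suppose that for each compact $Z\subset\Omega$, the space $X_k$ is Riemannian near $h_k(Z)$, and the points of $h_k(Z)$ have $\eta_k$-charts of a fixed radius, with $\eta_k\to0$.

The charts subconverge to isometries from Euclidean balls onto balls of $X$. Hence $\Omega$ is a flat manifold. After a fixed rescaling, Proposition 4 gives, for each open $U\Subset\Omega$ and large $k$, embeddings
$$F_k:U\to X_k\quad\text{with distortion}\to0\ \text{ and }\ d(F_k,h_k)\to0. \tag{1}$$
For compact $Z\subset U$ and large $k$, the image of $F_k$ contains a neighbourhood of $h_k(Z)$ of fixed size.

## 3. Improving a chart

We use two published results.

**Uhlenbeck's theorem** [Uh, Theorem 2.1]. Let $n\ge3$ and fix $n/2<p<n$. Consider a smooth $SO(n)$-connection on a closed Euclidean $n$-ball whose curvature $\mathcal F$ is sufficiently small in $L^{n/2}$. After a $W^{2,p}$ gauge transformation, its connection form $\omega$ satisfies $\|\omega\|_{W^{1,n/2}}\le C\|\mathcal F\|_{L^{n/2}}$.

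**Bourgain–Brezis inequality** [BB, VS]. If $\xi\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ is divergence free and $W$ is a compactly supported $W^{1,n}$ one-form, then
$$\Big|\int W(\xi)\Big|\le C\|\xi\|_{L^1}\|\nabla W\|_{L^n}.$$

By the Hahn–Banach theorem, there is then a one-form $Y$ with $\|Y\|_\infty\le C\|\nabla W\|_{L^n}$ and $\int(W-Y)(\xi)=0$ for all such $\xi$. Testing with $\xi=(\partial_j\varphi)e_i-(\partial_i\varphi)e_j$ gives
$$dY=dW,\qquad\|Y\|_\infty\le C\|\nabla W\|_{L^n}. \tag{2}$$

**Proposition 6.** There are $\varepsilon_1(n)>0$ and $C_1(n)$ with the following property. Let $\phi$ be a $1$-chart of radius $r$ at $x$ in a smooth manifold $(M,g)$. Suppose that $\|\mathrm{Rm}\|_{L^{n/2}(\phi(B_r))}\le\varepsilon$, where $0<\varepsilon\le\varepsilon_1$. Then $x$ has a $C_1\varepsilon$-chart of radius $r/10$.

*Proof.* Rescale so that $r=5$, and regard $g$ as a metric on $B_5$. All norms and operators below are Euclidean. The norms are comparable to those of $g$.

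*The coframe.* Apply Uhlenbeck's theorem to the Levi-Civita connection on $\bar B_4$. We obtain a $g$-orthonormal coframe $\theta^1,\dots,\theta^n$ of class $W^{2,p}$, hence continuous. By the Sobolev embedding its connection form satisfies $\|\omega\|_{L^n}\le C\varepsilon$. The structure equation $d\theta^i=-\sum_j\omega^i_j\wedge\theta^j$ gives
$$\|d\theta^i\|_{L^n(B_4)}\le C\varepsilon .$$

*Potential and harmonic term.* Fix $i$. Let $\tau=d\theta^i$ on $B_4$, extended by zero. Let $G\tau$ be its componentwise Newtonian potential, so that $(dd^*+d^*d)G\tau=\tau$. Put $V=d^*G\tau$. The Calderón–Zygmund inequality gives $\|V\|_{W^{1,n}(B_4)}\le C\varepsilon$.

The remainder
$$H=\tau-dV=d^*dG\tau$$
is closed and coclosed on $B_4$, so it is harmonic there. Since $\|H\|_{L^n(B_4)}\le C\varepsilon$, the mean value property gives $|H|\le C\varepsilon$ on $B_3$. The radial homotopy formula gives $H=d\alpha$ on $B_3$, with $|\alpha|\le C\varepsilon$.

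*Replacing the potential.* Apply (2) to $W=\chi V$, where $\chi\in C_c^\infty(B_4)$ equals $1$ on $B_3$. Then $\theta^i-Y-\alpha$ is bounded and closed on $B_3$. So it equals $df^i$ for a Lipschitz function $f^i$, and
$$|df^i-\theta^i|\le C\varepsilon\quad\text{a.e. on }B_3 .$$

Since $\theta^i$ is continuous, a sufficiently fine mollification of $f^i$ satisfies the same estimate on $B_2$, with $2C$ in place of $C$. The coframe is orthonormal, so the mollified map $f:(B_2,g)\to\mathbb R^n$ has distortion $\le C_1\varepsilon$. Finally $B_2\supset B_g(x,2/e)$, and Lemma 1 gives a $C_1\varepsilon$-chart of radius $\frac12$. ∎

## 4. Proof of Theorem B

Proposition 6 improves the distortion but loses radius. The next statement recovers the radius.

**Proposition 7.** Given $\kappa>0$, there are $\eta_2>0$ and $A\ge100$, depending on $n$ and $\kappa$, with the following property. Suppose that $\bar B(p,A)$ is compact, that $\mathrm{Vol}\,B(p,s)\ge\kappa s^n$ for $s\le A$, and that every point of $B(p,A)$ has an $\eta_2$-chart of radius $1$. Then $p$ has a $1$-chart of radius $20$.

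*Proof.* Otherwise take counterexamples $(M_k,p_k)$ with $A=k$ and $\eta_2=1/k$. The charts bound the covering numbers of balls of radius $\frac12$. As the metrics are length metrics, they then bound the covering numbers of $B(p_k,s)$ for each fixed $s$. A subsequence therefore converges to a complete connected flat manifold $(X,o)$. By (1), $\mathrm{Vol}\,B(o,s+1)\ge\kappa s^n$ for all $s$.

Write $X=\mathbb R^n/\Gamma$. A finite group of isometries has a fixed point, so $\Gamma$ is trivial or infinite. Suppose it is infinite. For each $m$, a Euclidean ball of radius $s+C(m,\Gamma)$ covers $B(o,s)$ at least $m$ times. Letting $s\to\infty$ gives $m\kappa\le|B_1|$ for all $m$, which is absurd.

So $X=\mathbb R^n$. The embedding (1) of $B_{22}$, recentred at the preimage of $p_k$, gives the required chart for large $k$. This is a contradiction. ∎

*Proof of Theorem B.* Take $\varepsilon_0\le\min(\varepsilon_1,\eta_2/C_1)$. For part 1, consider the statement

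> $S(r)$: every $x$ with $d(p,x)+Ar\le R$ has a $C_1\varepsilon$-chart of radius $r$.

Exponential charts and the compactness of $\bar B(p,R)$ show that $S(r)$ holds for all sufficiently small $r$.

Assume $S(r)$, and let $d(p,x)+2Ar\le R$. Proposition 7, applied at scale $r$, gives a $1$-chart of radius $20r$ at $x$. Its image lies in $B(x,20er)\subset B(p,R)$. Proposition 6 then gives a $C_1\varepsilon$-chart of radius $2r$. Thus $S(r)$ implies $S(2r)$. Hence $S(R/A)$ holds, which proves part 1 with $c_0=1/A$.

In part 2, every point has $C_1\varepsilon$-charts of every radius. Fix a point and let the radius tend to infinity. By Arzelà–Ascoli the charts subconverge to an $e^{C_1\varepsilon}$-bi-Lipschitz bijection $h:\mathbb R^n\to M$. After decreasing $\varepsilon_0$, apply Proposition 4 with $U=\mathbb R^n$ and $\eta=C\varepsilon$. The resulting smooth map has distortion $\le C\varepsilon$, and it is bijective by the last assertions of that proposition. ∎

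## 5. Proof of Theorem A

Normalize $\mathrm{diam}\,M=1$. In this section "bounded" and "uniform" refer to constants depending only on $n,K,\Lambda$ and on any parameters named.

Put $\eta=\eta_1/2$, and fix $\varepsilon\le\varepsilon_0(n,1/K)$ with $C_0\varepsilon\le\eta$. We construct a new metric on $M$ to which Corollary 5 applies. The neck analysis follows the pattern of [AC], together with the method of counting scales by a monotone quantity, as in [CN].

### Step 1. A conformal metric with uniform charts

Let $\sigma(x)$ be the largest $s\le1$ with $\|\mathrm{Rm}\|_{L^{n/2}(B(x,s))}\le\varepsilon$. This function is positive and $1$-Lipschitz.

Choose points successively. Let $p_j$ minimize $\sigma$ among the points $x$ with $d(x,p_i)\ge\sigma(x)+\sigma(p_i)$ for all $i<j$. The balls $B(p_j,\sigma(p_j))$ are disjoint. For $j\ge2$ we have $\sigma(p_j)<1$, so the integral of $|\mathrm{Rm}|^{n/2}$ over the $j$-th ball equals $\varepsilon^{n/2}$. The process therefore ends with a set $P$ of at most $1+\Lambda\varepsilon^{-n/2}$ points.

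Given $x$, take the first $i$ with $d(x,p_i)<\sigma(x)+\sigma(p_i)$. Then $\sigma(p_i)\le\sigma(x)$, so $d(x,P)<2\sigma(x)$. Put
$$r=d(\cdot,P),\qquad a=\min\sigma,\qquad\rho=\max(r,a),\qquad\hat g=\rho^{-2}g .$$
Since $\rho\le2\sigma$, Theorem B gives each $x$ an $\eta$-chart for $g$ of radius $c_0\rho(x)/2$. The function $\rho$ is $1$-Lipschitz. Using also the upper volume bound, we obtain:

- **(a)** $\hat g$ has $2\eta$-charts of uniform radius at all points.
- **(b)** Each slab $\{t\le\log\rho\le t+1\}$ has bounded $\hat g$-volume.

The number of slabs is not bounded. We show that all but boundedly many of them lie in cylinders.

### Step 2. Blow-ups

For $t\le0$ define the bounded continuous function
$$\Theta(t)=e^{-nt}\,\mathrm{Vol}_g\{r<e^t\}.$$
Call $t$ *$Q$-quiet* if $[t-Q,t+Q]\subset[\log a,0]$ and
$$\int_{\{|\log r-t|<Q\}}|\mathrm{Rm}|^{n/2}\le1/Q .$$
A $2Q$-separated set of numbers violating this inequality has at most $Q\Lambda$ elements. So for fixed $Q$, the numbers in $[\log a,0]$ that are not $Q$-quiet are covered by boundedly many unit intervals.

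Collapse $P$ to a point $o$, using the length metric $\min\{d(x,y),r(x)+r(y)\}$. It agrees with $d$ on each ball $B(x,r(x)/2)$. Take manifolds $M_k$ in our class and $Q_k$-quiet numbers $t_k$ with $Q_k\to\infty$. Rescale the quotients $M_k/P_k$ by $e^{-t_k}$. By Ahlfors regularity and the bound on $\#P_k$, a subsequence converges to a proper length space $(X,o)$. We call such a limit a *blow-up*. Write $r=d(o,\cdot)$ on $X$, and $X^*=X\setminus\{o\}$.

Apply Theorem B to the balls $B(x,r(x)/2)$, on which the curvature integral tends to zero. It follows that $X^*$ is a flat manifold and that the embeddings (1) exist. In the rescaled manifolds $\{r<\delta\}$ has volume $O(\delta^n)$. The level sets of $r$ in $X^*$ are null, since $|\nabla r|=1$ almost everywhere. Therefore, locally uniformly in $t$,
$$\Theta_k(t_k+t)\longrightarrow\Theta_X(t):=e^{-nt}v(e^t),\qquad v(s)=\mathrm{Vol}\{0<r<s\}. \tag{3}$$

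**Lemma 8.** The function $\Theta_X$ is nonincreasing. If it is constant, then $X^*$ is a cone $dr^2+r^2g_\Sigma$, where $\Sigma$ belongs to a finite list $\mathcal S=\mathcal S(n,K,\Lambda)$ of closed, possibly disconnected, Riemannian manifolds.

*Proof.* Let $x\in X^*$. Let $q$ be the point at a small distance $\delta$ from $o$ on a minimizing geodesic from $o$ to $x$. Develop a thin neighbourhood of the segment $qx$ into $\mathbb R^n$. For $y$ near $x$ we get $r(y)\le\delta+|y-q|$, with equality at $x$. Thus $r^2$ has smooth upper barriers at $x$ with Hessian at most $(2+O(\delta))g$.

It follows that $r^2-|y|^2$ is concave in local Euclidean coordinates. So $\mu=2n-\Delta r^2$ is a nonnegative measure on $X^*$. For $0\le\varphi\in C_c^\infty(0,\infty)$, the coarea formula gives
$$0\le\int\varphi(r)\,d\mu=\int\big(2n\varphi(r)+2r\varphi'(r)\big)\,d\mathrm{Vol}=2\int_0^\infty(s^n\varphi)'\,s^{1-n}v'(s)\,ds .$$
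Hence $s^{1-n}v'(s)$ is nonincreasing, and so is $s^{-n}v(s)$.

If $s^{-n}v(s)$ is constant, the same identity gives $\mu=0$. A concave harmonic function is affine, so $r$ is smooth and $\mathrm{Hess}\,r^2=2g$. The flow of $\nabla r$ identifies $X^*$ with the cone over the compact manifold $\Sigma=\{r=1\}$. Since the cone is flat, $\Sigma$ has constant curvature $1$.

As $n\ge3$, each component of $\Sigma$ is a space form $S^{n-1}/\Gamma$. The charts bound the volume of each component from below, and $\mathrm{Vol}\,\Sigma=n\Theta_X$ is bounded above. So the number of components and the orders $|\Gamma|$ are bounded. Finally, $O(n)$ has finitely many conjugacy classes of subgroups of each finite order. ∎

### Step 3. Almost all scales are conical

Call $t$ *$Q$-good* if it is $Q$-quiet and $\Theta$ oscillates by at most $1/Q$ on $[t-Q,t+Q]$.

**Lemma 9.** For fixed $Q$, the numbers in $[\log a,0]$ that are not $Q$-good are covered by boundedly many unit intervals.

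*Proof.* Let $\mathcal D=\{\mathrm{Vol}(\Sigma)/n:\Sigma\in\mathcal S\}$, and fix a number $b\notin\mathcal D$.

There is $L$ such that every blow-up with $\Theta_X(0)=b$ has $\Theta_X(-L)>b>\Theta_X(L)$. Otherwise, by monotonicity, there would be blow-ups with $\Theta_X=b$ on arbitrarily long intervals. Recentring and taking a diagonal sequence would give a blow-up with $\Theta_X\equiv b$, contrary to Lemma 8.

By (3) and compactness, there is $Q_b$ such that every $Q_b$-quiet $t$ with $\Theta(t)=b$ satisfies
$$\Theta(t-L)>b,\qquad\Theta<b\ \text{ on }[t+L,t+2L]. \tag{4}$$

Let $I$ be an interval of $Q_b$-quiet numbers. We claim that $I\cap\Theta^{-1}(b)$ has diameter at most $L$. If not, choose $t$ in this set such that the set meets $[t+L,\infty)$, and let $t'$ be its first point there. By (4), $t'>t+2L$ and $\Theta<b$ on $[t+L,t')$. This contradicts $\Theta(t'-L)>b$.

The numbers that are not $Q_b$-quiet lie in boundedly many unit intervals. Hence the whole set $\Theta^{-1}(b)\cap[\log a,0]$ is covered by boundedly many unit intervals, with a bound depending on $b$.

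Apply this to a fixed finite set of values $b\notin\mathcal D$ that meets every interval of length $1/Q$ in the possible range of $\Theta$. A $Q$-quiet number at distance more than $Q$ from all these level sets is $Q$-good. ∎

### Step 4. Good intervals are cylinders

**Lemma 10.** There is a uniform $Q$ with the following property. Let $[t_0,t_1]$ be an interval of $Q$-good numbers with integer endpoints. Then there are $\Sigma\in\mathcal S$ and an embedding
$$F:\big(\Sigma\times(t_0,t_1),\ g_\Sigma+dt^2\big)\to(M,\hat g)$$
of distortion $\le\eta$, such that $|\log r\circ F-t|\le\frac12$ and the image contains $\{t_0+1\le\log r\le t_1-1\}$.

*Proof.* With $t=\log r$ we have $r^{-2}(dr^2+r^2g_\Sigma)=dt^2+g_\Sigma$. Let $\delta>0$. By Lemma 8, (1) and compactness, the following holds when $Q$ is large. For each integer $j\in[t_0,t_1]$ there are $\Sigma_j\in\mathcal S$ and an embedding
$$F_j:\Sigma_j\times(j-5,j+5)\to(M,\hat g)$$
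of distortion $\le\delta$, with $|\log r\circ F_j-t|\le\delta$, whose image contains $\{|\log r-j|\le4\}$.

The maps $F_{j+1}^{-1}F_j$ and $F_j^{-1}F_{j+1}$ are defined for $j-2<t<j+3$. They have distortion $\le2\delta$ and change $t$ by at most $2\delta$. As $\delta\to0$, such pairs (translated in $t$) subconverge to mutually inverse isometries preserving $t$. These have the form $\gamma\times\mathrm{id}$.

Since $\mathcal S$ is finite, for any $\delta'>0$ and sufficiently small $\delta$ there are therefore isometries $\gamma_j:\Sigma_j\to\Sigma_{j+1}$ such that $F_{j+1}^{-1}F_j$ is $\delta'$-close to $\gamma_j\times\mathrm{id}$ on $\Sigma_j\times[j-1,j+2]$. Precompose the $F_j$ successively with isometries, so that all $\Sigma_j$ equal one $\Sigma$ and all $\gamma_j$ are the identity. The errors do not accumulate, because we compose with exact isometries.

Define $h=F_j$ on $\Sigma\times[j-\frac12,j+\frac12)$. Fix $\eta'$ much smaller than $\eta$. Multiply both metrics by a large uniform constant, so that all cylinders over members of $\mathcal S$ have $\eta'/2$-charts of radius $200$. Then choose $\delta'$ and $\delta$ so small that Proposition 4 applies to $h$, with parameter $\eta'$ and $U=\Sigma\times[t_0,t_1]$.

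The resulting map $F$ has distortion $\le\eta$. In the rescaled metrics it is $C\eta'$-close to $F_j$ where $|t-j|\le1$. If $F(x)=F(y)$, then $t(x)$ and $t(y)$ are close. Comparison with a single $F_j$ then gives $d(x,y)\le C\eta'$, so $x=y$.

A point with $t_0+1\le\log r\le t_1-1$ has the form $F_j(x)$, where $j$ is an integer nearest to $\log r$. It lies within rescaled distance $\frac12$ of $h(x)$, so it is in the image of $F$. ∎

### Step 5. Shortening the cylinders

Fix $Q$ as in Lemma 10. By Lemma 9, we can choose boundedly many disjoint $Q$-good intervals $[t_0,t_1]$, with integer endpoints and length at least $10$, whose complement in $[\log a,0]$ is covered by boundedly many unit intervals.

On each of them choose:

- a smooth $w>0$, equal to $1$ within distance $4$ of the endpoints, with $\int w\,dt\le9$;
- a cut-off $\beta(t)\in[0,1]$, equal to $0$ within distance $2$ of the endpoints and to $1$ at distance at least $3$ from them.

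The metric $g_w=g_\Sigma+w^2dt^2$ is a product cylinder of length at most $9$. On the image of $F$, replace $\hat g$ by the metric $\tilde g$ with
$$F^*\tilde g=(1-\beta)F^*\hat g+\beta g_w .$$
Elsewhere put $\tilde g=\hat g$. The region modified in one cylinder meets no other cylinder. Since $w=1$ wherever $\beta<1$, the map $F$ has distortion $\le\eta$ from $g_w$ to $\tilde g$.

So the points of $F(\Sigma\times[t_0+1,t_1-1])$ have $2\eta$-charts of uniform radius for $\tilde g$. At all other points, the charts from (a) miss the modified regions after a uniform shrinking.

Each cylinder now has bounded volume, and there are boundedly many cylinders. The rest of $M$ lies in boundedly many slabs, so it has bounded volume by (b). Corollary 5 applies to $(M,\tilde g)$ and proves Theorem A. ∎

## 6. Proof of Theorem C

Constants here may depend on $N$. We use two further published results.

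- The Michael–Simon inequality [MS]: on an immersed $n$-manifold with mean curvature vector $\vec H$, every compactly supported Lipschitz function satisfies $\|\varphi\|_{n/(n-1)}\le C\int(|\nabla\varphi|+|\vec H||\varphi|)$.
- Geometric rigidity ([FJM] for $q=2$, [CS] for $1<q<\infty$): for a ball $B\subset\mathbb R^n$ and $G\in W^{1,q}(B;\mathbb R^n)$, some $O\in SO(n)$ satisfies $\|DG-O\|_{L^q(B)}\le C(n,q)\|\mathrm{dist}(DG,SO(n))\|_{L^q(B)}$.

*Part 1.* By Hölder's inequality, the $\vec H$ term in the Michael–Simon inequality can be absorbed. The volume $V(s)$ of an intrinsic ball then satisfies $V^{(n-1)/n}\le CV'$, so $V(s)\ge cs^n$. The Gauss equation gives $\|\mathrm{Rm}\|_{n/2}\le C\varepsilon^2$. Theorem B provides a diffeomorphism $\Phi:\mathbb R^n\to M$ of distortion $\le C\varepsilon^2$.

Put $F=\iota\circ\Phi$. It remains to bound $|F(x)-F(y)|$ from below. Let $\tau$ be the oriented unit tangent $n$-vector of $F$. Then $\|\nabla\tau\|_{L^n(\mathbb R^n)}\le C\varepsilon$. On $B=B(x,2|x-y|)$, the Sobolev–Poincaré inequality gives a value $\tau_0$ of $\tau$ with
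$$\frac1{|B|}\int_B|\tau-\tau_0|^{2n}\le(C\varepsilon)^{2n}.$$
Rotate so that $\tau_0=e_1\wedge\dots\wedge e_n$, and write $F=(G,G')\in\mathbb R^n\times\mathbb R^{N-n}$. Pointwise,
$$\mathrm{dist}(DG,SO(n))+|DG'|\le C(\varepsilon^2+|\tau-\tau_0|).$$
Geometric rigidity with $q=2n$ and Morrey's inequality give $|F(x)-F(y)-(O(x-y),0)|\le C\varepsilon|x-y|$. This proves part 1.

*Part 2.* Fix $x_0$. Choose an affine $\ell$ so that $u-\ell$ and its gradient have mean zero on $B(x_0,2s)$. Let $\chi$ be a standard cut-off supported in that ball and equal to $1$ on $B(x_0,s)$. By Poincaré's inequality, $\tilde u=\ell+\chi(u-\ell)$ satisfies
$$\|D^2\tilde u\|_{L^n(\mathbb R^n)}\le C\|D^2u\|_{L^n(B(x_0,2s))},$$
which tends to $0$ with $s$.

The mollifications $u_k$ of $\tilde u$ obey the same bound and converge uniformly. Put $J=(1+|\nabla u_k|^2)^{1/2}$. The graph of $u_k$ has area element $J\,dx$ and satisfies $|\mathrm{II}|\le|D^2u_k|/J$. Hence $\|\mathrm{II}\|_{L^n}\le\|D^2u_k\|_{L^n}$.

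For small $s$, part 1 gives $L$-bi-Lipschitz parametrizations of these graphs. Normalize them to send $0$ to $(x_0,u_k(x_0))$. A subsequence converges to an $L$-bi-Lipschitz map of $\mathbb R^n$ onto the graph of $\tilde u$. Restrict it to a small ball. ∎

## 7. Proof of Theorem D

We first construct a null set on which no bi-Lipschitz map into $\mathbb R^n$, with a given constant, can stretch all curves. The idea is Bishop's [Bi]: holes of relative size $a$ remove volume of order $a^n$, while avoiding them costs length of order only $a^{n+1}$. We then corrugate a graph over this set, as in the Nash–Kuiper construction.

**Lemma 11.** Let $Z\subset\mathbb R^n$ be $d$-separated, $0<b\le d/100$ and $T\ge d$. For every curve $\Gamma$ of length $\ell$ there is a curve in its $10T$-neighbourhood that avoids the balls $B(z,b)$, $z\in Z$, has endpoints within $2d$ of those of $\Gamma$, and has length at most
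$$\big(1+C(b/d)^{n+1}+Cd/T\big)\ell+Cd .$$

*Proof.* Cut $\Gamma$ into at most $\ell/T+1$ arcs of length at most $T$, and replace each arc by its chord $I$. Consider translates $I+w$ with $w\perp I$ and $|w|<d$.

At most $C(|I|/d+1)$ points of $Z$ lie within $2d$ of $I$. Each lies within $b$ of $I+w$ for a fraction at most $(b/d)^{n-1}$ of the vectors $w$. So some translate meets at most $C(|I|/d+1)(b/d)^{n-1}$ of the balls.

For each such ball $B(z,b)$, displace the translate in a normal direction by a trapezoidal function. The displacement is $2b$ within distance $b$ of the foot of $z$, and vanishes beyond distance $d/4$. The displaced part avoids $B(z,b)$ and lies in $B(z,d/3)$, so it meets no other ball or displaced part. The added length is at most $Cb^2/d$.

Consecutive modified chords have endpoints at most $4d$ apart. Join these by segments, detouring along the boundary of any ball that is met. Each join has length at most $2\pi d$. Summing the lengths gives the bound. ∎

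**Lemma 12.** Let $K\ge1$ and $R=10K^2$. There is a compact null set $E\subset\bar B_R$ with the following property. For every $K$-bi-Lipschitz $h:\bar B_R\to\mathbb R^n$, some curve $\gamma$ in $E$ has endpoints within $\frac14$ of $0$ and $e_1$, and
$$\mathrm{length}(h\circ\gamma)\le2|h(0)-h(e_1)|+1 .$$

*Proof.* Let $C$ be the constant of Lemma 11. Put $a_j=\alpha j^{-1/n}$, with $\alpha$ so small that $2K^2\alpha\le\frac1{100}$ and $\sum_jC(2K^2a_j)^{n+1}\le\frac14$.

Let $E_0=\bar B_R$. Obtain $E_j$ from $E_{j-1}$ by deleting the open balls of radius $a_js_j$ centred on $s_j\mathbb Z^n$. Put
$$d_j=s_j/K,\qquad b_j=2Ka_js_j,\qquad T_j=\sqrt{s_j}.$$
Choose the $s_j$ successively, so small that
$$|E_j|\le\big(1-\tfrac12|B_1|a_j^n\big)|E_{j-1}|,\qquad\sum_j(C+10)T_j\le\frac1{4K},\qquad\sum_{i>j}10T_i\le\frac{b_j}2 .$$
The first condition can be met because the periodic holes equidistribute as $s_j\to0$. Since $\sum a_j^n=\infty$, the set $E=\bigcap E_j$ is null.

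Given $h$, start with the segment from $h(0)$ to $h(e_1)$, of length $\ell_0\le K$. Apply Lemma 11 successively with $Z_j=h(s_j\mathbb Z^n\cap\bar B_R)$ and $d_j,b_j,T_j$. All the resulting curves have length at most $e^{1/2}(\ell_0+\frac14)\le2\ell_0+1$. A subsequence converges to a curve $\Gamma$ with the same length bound.

The endpoints of $\Gamma$ are within $1/(4K)$ of $h(0)$ and $h(e_1)$. Its distance from $Z_j$ is at least $b_j/2$. It lies in $B(h(0),2K)$, which is contained in $h(B_R)$ by invariance of domain. Thus $\gamma=h^{-1}\circ\Gamma$ lies in $B_{2K^2}$ and avoids every deleted ball. ∎

**Sums with small BMO norm.** We use the seminorm $\|G\|_{\rm BMO}=\sup_B\inf_c|B|^{-1}\int_B|G-c|$. Let $G_j$ be continuous compactly supported fields with $\|G_j\|_{\rm BMO}\le\delta$. Suppose there are radii $r_j\downarrow0$ such that
$$G_1+\dots+G_j\text{ oscillates by at most }\delta\text{ on balls of radius }r_j,\qquad\|G_{j+1}\|_{L^1}\le2^{-j}\delta|B_{r_j}|. \tag{5}$$
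Then $\|\sum G_j\|_{\rm BMO}\le3\delta$. Indeed, take a ball of radius $r\in(r_j,r_{j-1}]$, where $r_0=\infty$. The terms before $G_j$, the term $G_j$, and the terms after it each contribute at most $\delta$.

**The smooth example.** Fix $0<\delta<1$ and $L\ge1$. Choose an integer $m$ with $\delta\sqrt m>42L^2$. Take $E$ from Lemma 12 with $K=L(1+2m)$. Define
$$u=\sum_{j=1}^mu_j,\qquad u_j(x)=\delta\lambda_j^{-1}\chi_j(x)\sin(\lambda_jx_1),$$
with the following successive choices.

- The cut-off $\chi_j\in C_c^\infty(B_{R+1};[0,1])$ equals $1$ on $E$. Since $E$ is null, its support can have arbitrarily small measure.
- The frequency $\lambda_j\in4\pi\mathbb N$ satisfies $\lambda_j\ge4\lambda_{j-1}$ and $\lambda_j\ge\|\nabla\chi_j\|_\infty$. Thus $|\nabla u_j|\le2\delta$.

Taking the supports small enough gives (5) for $G_j=\nabla u_j$, with $2\delta$ in place of $\delta$. So $\|\nabla u\|_{\rm BMO}\le6\delta$. Also $|u|\le1$, and $F(x)=(x,u(x))$ is $(1+2m)$-bi-Lipschitz.

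Suppose that $\Psi$ is an $L$-bi-Lipschitz embedding of $F(\bar B_R)$ into $\mathbb R^n$. Then $h=\Psi\circ F$ is $K$-bi-Lipschitz and $|h(0)-h(e_1)|\le3L$. The curve $\gamma\subset E$ of Lemma 12 satisfies
$$\mathrm{length}(F\circ\gamma)\le L(6L+1)\le7L^2. \tag{6}$$

On $E$ we have $u(x)=w(x_1)$, where $w'=\delta f$ and $f(t)=\sum_j\cos\lambda_jt$. The first coordinate of $\gamma$ crosses $[\frac14,\frac34]$, so
$$\mathrm{length}(F\circ\gamma)\ge\delta\int_{1/4}^{3/4}|f| .$$
On this interval the mean of $f^2$ is $m/2$. The mean of $f^4$ is at most $m^2$, since four of the frequencies can cancel only in pairs. By Hölder's inequality, the mean of $|f|$ is at least $(m/2)^{3/2}/m\ge\sqrt m/3$. So the length is at least $\delta\sqrt m/6>7L^2$, contradicting (6).

**The example with one singular point.** Let $u^{(L)}$, $L=1,2,\dots$, be the functions just constructed. Consider the copies $\mu_Lu^{(L)}((x-2^{-L}e_1)/\mu_L)$. This rescaling preserves the BMO norm of the gradient and acts on the graph by a similarity.

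Choose $\mu_L$ decreasing so fast that the rescaled balls $B_{R+1}$ are disjoint and shrink to $0$, and that the gradients satisfy (5) with $6\delta$. The sum is continuous, lies in $W^{1,1}$, and is smooth away from $0$. Its gradient has BMO norm at most $18\delta$. No neighbourhood of the singular point in its graph embeds bi-Lipschitzly into $\mathbb R^n$.

**The chord-arc conditions.** Let $u$ be either example, let $S$ be its graph, and let $X=(x,u(x))$. Let $q$ be the mean of $\nabla u$ on $B(x,r)$. Put
$$J=\sqrt{1+|\nabla u|^2},\qquad J_q=\sqrt{1+|q|^2},\qquad\nu_B=(-q,1)/J_q .$$
The John–Nirenberg and Morrey inequalities give $|u(y)-u(x)-q\cdot(y-x)|\le C\delta r$ on $B(x,r)$. This gives the flatness condition.

It also shows that the projection $D\subset B(x,r)$ of $S\cap B(X,r)$ lies between the two ellipsoids
$$|y-x|^2+(q\cdot(y-x))^2<(1\pm C\delta)^2r^2 .$$
Hence $J_q|D|=(1+O(\delta))|B_r|$. Finally,
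$$|J-J_q|\le|\nabla u-q|,\qquad J\,|\nu-\nu_B|\le2|\nabla u-q| .$$
Integrating over $D$ gives the area and normal conditions. Thus $S$ is a $C\delta$-chord-arc surface. Taking $\delta$ small proves Theorem D. ∎
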